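\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\we}{\wedge}

\begin{document}

\title{The crystalline surface diffusion flow in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove short-time existence and uniqueness for the surface diffusion flow of closed plane curves with finite dissipation, for every crystalline anisotropy and every mobility, and more generally for every convex anisotropy with a compatible mobility. Facets are free to break and to merge. We also show that Wulff shapes are exponentially stable and that a flow exists from every smooth Jordan curve.
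\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Below its roughening temperature a crystal has flat facets, and it often changes shape through the migration of atoms along its surface. In two dimensions the surface energy of a crystal $F$ is
\[
P=\int_{\pa F}\vp(\nu)\,ds,
\]
where $\nu$ is the outer normal and $\vp$ is the support function of a convex body $W$, the \emph{Wulff shape}. Facets of $W$ correspond to directions at which $\vp$ is not differentiable, and $\vp$ is called \emph{crystalline} when $W$ is a polygon, see \cite{T}. Following Mullins \cite{Mu}, the flux of atoms is proportional to the tangential gradient of the chemical potential $\mu$, which is the first variation of $P$. The normal velocity is then
\begin{equation}\label{flow}
V=\pa_s(m\,\pa_s\mu),\qquad \mu=\operatorname{div}_\tau N,\qquad N\in\pa\vp(\nu).
\end{equation}
Here $m>0$ is a mobility depending on the orientation and $N$ is the \emph{Cahn--Hoffman field}. On a facet $N$ is not determined by $\nu$, so it is one of the unknowns.

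When $\vp$ is smooth and elliptic, \eqref{flow} is a fourth order parabolic equation whose local theory is well understood. We refer to \cite{EG,EMS} for the isotropic case and to \cite{FJM,Ku} for smooth anisotropies coupled with elasticity.

The crystalline flow was proposed by Cahn and Taylor \cite{CT} and computed by Carter, Roosen, Cahn and Taylor \cite{CRCT}. As long as a polygon keeps the same facets, it moves by a system of ordinary differential equations. However, facets may break, and then that system no longer describes the motion. The rigorous theory has concerned models for graphs of the type $u_t=-\pa_x^3(f'(u_x))$. These are gradient flows of a convex functional in a fixed Hilbert space, see \cite{Ka,GKL} and the survey \cite{GP}. The work closest to ours is due to M.-H.~Giga and Y.~Giga \cite{GG}. They show that a special class of periodic piecewise linear profiles is preserved for a short time, and they give examples of splitting and merging facets. For closed curves there is no fixed Hilbert space. Nor is there a comparison principle, on which the theory of the second order crystalline flow rests \cite{CMNP,GP}. As far as we know, existence and uniqueness for \eqref{flow} have remained open even when $W$ is a square and the initial curve is a general polygon with horizontal and vertical sides.

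Our first result, Theorem~\ref{main}, solves this problem. Every closed curve having a Cahn--Hoffman field with $\mu\in H^1$ generates a unique solution of \eqref{flow} for a short time, and this solution is a limit of classical flows for smooth anisotropies. The theorem applies to
\begin{itemize}
\item[(a)] every crystalline $\vp$, with an arbitrary mobility;
\item[(b)] every convex $\vp$, with $m=1/\vp$;
\item[(c)] every $W$ of class $C^{1,1}$, possibly with facets, with any $m\in C^{1,1}$.
\end{itemize}
All three are instances of the compatibility condition \eqref{H} below. In Theorem~\ref{stab} we show that curves with small dissipation evolve for all times and converge exponentially fast to a Wulff shape. In Theorem~\ref{smoothdata} we construct a flow from any smooth Jordan curve, although such a curve need not have a continuous Cahn--Hoffman field.

Let us describe the proofs. Our starting point is the idea of Fusco, Julin and Morini \cite{FJM}, see also \cite{AFJM}, of deriving both the local theory and the stability from the time derivative of the dissipation
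\[
D=\int m\,(\pa_s\mu)^2\,ds .
\]
This derivative is governed by the second variation of the energy, up to a cubic term. The quantity $D$ suits our problem because it makes sense for polygons. In \cite{FJM} the error terms are absorbed by means of the ellipticity of $\vp$, which we do not have. We show that they can be absorbed with constants \emph{independent of the ellipticity} (Lemma~\ref{key}). When $m=1$, the reason is that the degenerate second variation still controls the oscillation of $\mu\mu_{ss}-\frac12\mu_s^2$. This expression is familiar from thin film equations, and the estimate is in the spirit of Bernis' inequalities \cite{B}. Constructing crystalline flows from uniform estimates for smooth anisotropies is the strategy of \cite{CN,MNP} for second order equations, and \eqref{H} is reminiscent of the $\vp$-regular mobilities of \cite{CMNP}. For uniqueness we estimate the signed area between two solutions, which is a geometric version of the $H^{-1}$ contraction known for graphs. The only coercivity used is the monotonicity of $\pa\vp$.

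In Section~\ref{sec2} we define admissible curves and solutions. Existence and uniqueness are proved in Section~\ref{sec3}, stability in Section~\ref{sec4}, and smooth initial curves are treated in Section~\ref{sec5}. The Appendix contains the proof of an approximation lemma.

Two questions are left open. Condition \eqref{H} excludes some non-crystalline pairs, for example a lens-shaped $W$ with $m=1$. Moreover, for the smooth initial curves of Section~\ref{sec5} we prove existence but not uniqueness.

\section{Preliminary results}\label{sec2}

\subsection{Anisotropies and mobilities}
Let $\T=\R/\mathbb Z$ and $y\we z=y_1z_2-y_2z_1$. Unless a measure is displayed, integrals and the norms $\|\cdot\|_p$ are taken over $\T$ with respect to $dx$. The unit tangent $\tau$ and the normal $\nu$ satisfy $\nu\we\tau=1$, so that $z\we\tau=z\cdot\nu$. From now on we regard $\vp$ and $m$ as functions of the tangent, and we set
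\[
\vp(y)=\max_{z\in W}z\we y,\qquad \rho(y)=\frac{|y|}{m(y/|y|)} .
\]
No symmetry is required. We assume throughout that for some $\Lambda\ge1$
\begin{equation}\label{H}
\Lambda^{-1}|y|\le\vp(y),\rho(y)\le\Lambda|y|,\qquad \Lambda\vp+\rho\ \text{ and }\ \Lambda\vp-\rho\ \text{ are convex.}
\end{equation}
If primes denote derivatives on the unit circle with respect to the angle $\theta$, the convexity means that $|\rho+\rho''|\le\Lambda(\vp+\vp'')$ as measures. This clearly holds in cases (b) and (c). For (a) see Remark~\ref{cryst}.

We call $(\vp,\rho)$ a \emph{smooth pair} if both functions are smooth on the circle and $\vp+\vp''>0$. By $(\vp_n,\rho_n)\to(\vp,\rho)$ we mean uniform convergence on the circle of pairs satisfying \eqref{H} with the same $\Lambda$. Convolution in $\theta$ with the heat kernel shows that every pair is a limit of smooth pairs.

\subsection{Admissible curves}
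The following is a variant of the $\vp$-regularity of \cite{BNP,MNP}.

\begin{definition}
A Lipschitz map $\ga:\T\to\R^2$ with $\rho(\ga_x)\equiv L>0$ is \emph{admissible} if it has a \emph{Cahn--Hoffman field}, that is, a Lipschitz map $N:\T\to W$ such that
\[
N\we\ga_x=\vp(\ga_x),\qquad N_x=\mu\ga_x\quad\text{a.e.},\qquad \mu\in H^1(\T).
\]
It is \emph{$R$-admissible} if in addition $R^{-1}\le L\le R$ and $\|\mu\|_{H^1}\le R$.
\end{definition}

We use the weighted arclength $d\si=\rho(\ga_x)\,dx=ds/m$, and we put
\[
j=\mu_\si=m\,\pa_s\mu,\qquad D=\int j^2d\si,\qquad P=\int\vp(\ga_x),\qquad A=\frac12\int\ga\we\ga_x .
\]
Note that $\Lambda^{-2}L\le P\le\Lambda^2L$. The Cahn--Hoffman fields of $\ga$ form a convex set of maps into $\pa W$, so they all have the same degree $\omega$. Since $\int\mu\,\vp(\ga_x)=\int N\we N_x=2\omega|W|$, we have
\begin{equation}\label{mean}
\bigl\|\mu-2\omega|W|/P\bigr\|_\infty\le(LD)^{1/2}.
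\end{equation}
In particular $D$ attains a minimum $\D(\ga)$ among these fields.

\begin{remark}\label{cryst}
Let $W$ be a polygon, oriented counterclockwise. On the set where $\tau$ is not the direction of a side of $W$, the field $N$ is a vertex, so $\mu=\mu_x=0$ a.e.\ there. Hence \eqref{flow} involves only the values of $m$ at the directions of the sides. Given any such values, we take $\rho$ linear on each cone between consecutive directions, and \eqref{H} holds.

A closed polygonal curve is admissible whenever the normals of any two consecutive sides lie in the closed normal cone of one vertex of $W$. Indeed, let $N$ equal that vertex near the corner and interpolate smoothly along the sides. These curves include the usual admissible polygons of crystalline motion.
\end{remark}

We need an analogue of $N$ for $\rho$. A Lipschitz map $M:\T\to\R^2$ is a \emph{transversal field} for $(\ga,N)$ if
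\begin{equation}\label{M}
|\rho(y)-M\we y|\le\Lambda\bigl(\vp(y)-N\we y\bigr)\quad\text{for all }y\in\R^2,\qquad |M_x|\le\Lambda^2L|\mu| .
\end{equation}
Take $y=\ga_x(x_0)$. For a.e.\ $x_0$ the right-hand side of the first inequality vanishes at $x_0$ together with its derivative. Hence $M\we\ga_x=L$ and $M_x\we\ga_x=0$, so that $M_x=\lambda\mu\ga_x$ with $|\lambda|\le\Lambda^3$. Also $\Lambda^{-1}\le|M|\le C(\Lambda)$. We will often use the identity
\begin{equation}\label{frame}
(M\we y)\,z=(z\we y)\,M+(M\we z)\,y .
\end{equation}

For a smooth pair and a smooth curve we have $N=\vp\nu+\vp'\tau$, and $M=\rho\nu+\rho'\tau$ is transversal by \eqref{H}. Let $\vartheta$ be a primitive of $\rho(\vp+\vp'')$, evaluated at the angle of the curve, and let $g=\rho^3(\vp+\vp'')$. The vector $\ga_\si=\tau/\rho$ has derivative $-M/g$ with respect to $\vartheta$, and
\begin{equation}\label{frenet}
\mu=\vartheta_\si,\qquad \ga_{\si\si}=-\frac\mu g\,M,\qquad M_\si=\lambda\mu\ga_\si,\qquad\lambda=\frac{\rho+\rho''}{\vp+\vp''}.
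\end{equation}
Take the scalar product of the second equation with $\mu fM$ and integrate by parts. This gives, for every smooth $f\ge0$,
\begin{equation}\label{weight}
\int\frac{\mu^2}{g}f\,d\si\le C(\Lambda)\int\bigl(|(\mu f)_\si|+\mu^2f\bigr)\,d\si .
\end{equation}
This inequality will replace a lower bound on $g$.

\begin{lemma}\label{closure}
Let $(\vp_n,\rho_n)\to(\vp,\rho)$ and let $\ga_n(\cdot,t)$, $t\in[0,T]$, be $R$-admissible for the $n$-th pair, with fields $N_n,M_n$. Assume that $\ga_n\to\ga$ and $L_n\to L$ uniformly, and that $(N_n,M_n,\mu_n)\rightharpoonup(N,M,\mu)$ in $L^2(0,T;H^1)$. Then for a.e.\ $t$ the curve $\ga(t)$ is $R$-admissible with data $L,N,\mu$. If $\mu_n\to\mu$ in $L^2$, then $M$ is transversal. If nothing depends on $t$, then also $P_n\to P$, $\omega_n\to\omega$ and $D\le\liminf D_n$.
\end{lemma}

\begin{proof}
Integrating by parts we see that
\begin{equation}\label{prod}
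f_n\rightharpoonup f\ \text{ in }L^2(0,T;H^1)\quad\Longrightarrow\quad f_n\ga_{n,x}\rightharpoonup f\ga_x .
\end{equation}
Thus $N_x=\mu\ga_x$, $M\we\ga_x=L$ and $\vp_n(\ga_{n,x})\rightharpoonup N\we\ga_x$. By convexity, $N\in W$ and $N\we\ga_x\ge\vp(\ga_x)$, so equality holds. The first inequality in \eqref{M} is preserved under weak limits, and it yields $\rho(\ga_x)=M\we\ga_x=L$. The second is preserved if $\mu_n$ converges strongly. The remaining assertions follow at once.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lemma}\label{approx}
Let $\ga$ be admissible with field $N$, and let smooth pairs $(\vp_n,\rho_n)$ converge to $(\vp,\rho)$. There are smooth curves $\ga_n$, admissible for the $n$-th pair, such that $\ga_n\to\ga$ and $N_n\to N$ uniformly, $L_n\to L$, and $\mu_n\to\mu$ in $H^1$.
\end{lemma}

By the two lemmas, every $(\ga,N)$ has a transversal field. Moreover $N_x\in BV$, because \eqref{frenet} and \eqref{weight} with $f=1$ bound $N_{n,xx}$ in $L^1$. For any transversal $M$, differentiating $M\we N_x=L\mu$ gives $M\we(N_{xx}-\mu_x\ga_x)=0$. Hence, if $\ga$ is $R$-admissible, there is a measure $\pi$ such that
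\begin{equation}\label{BV}
N_{xx}=\mu_x\ga_x-M\pi,\qquad |N_{xx}|(\T)+|\pi|(\T)\le C(\Lambda,R).
\end{equation}

\subsection{The notion of solution}
Equation \eqref{flow} reads $\ga_t\we\ga_x=j_x$. By \eqref{frame} this is formally equivalent to \eqref{eq} below, where $a=M\we\ga_t$ is a tangential velocity.

\begin{definition}\label{sol}
A continuous map $\ga:\T\times[0,T]\to\R^2$ is a \emph{solution} if there are $R$ and measurable $N,M,a$ with the following properties. For a.e.\ $t$ the curve $\ga(t)$ is $R$-admissible with Cahn--Hoffman field $N(t)$ and transversal field $M(t)$. Moreover $j\in L^2(0,T;L^\infty)$, $a\in L^2(0,T;W^{1,\infty})$ and
\begin{equation}\label{eq}
\ga_t=L^{-1}(j_xM+a\ga_x)\qquad\text{in }L^2(0,T;H^{-1}).
\end{equation}
\end{definition}

By Lemma~\ref{closure}, $\ga(t)$ is then $R$-admissible for every $t$. The next lemma says that $\ga_t\we\ga_x=j_x$ holds in the sense of distributional Jacobians.

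\begin{lemma}\label{area}
Every solution satisfies $\pa_t(\ga\we\ga_x)-\pa_x(\ga\we\ga_t)=2j_x$.
\end{lemma}

\begin{proof}
Write $f^h=f(\cdot+h)$ and $d_h=(\ga^h-\ga)/h$. The product rule in $L^2(H^1)\cap H^1(H^{-1})$ gives
\[
\pa_t(\ga\we d_h)-h^{-1}\bigl((\ga\we\ga_t)^h-\ga\we\ga_t\bigr)=\ga_t\we d_h+(\ga_t\we d_{-h})^h .
\]
By \eqref{eq}, $L\ga_t\we d_h=j_x\,M\we d_h+a\,\ga_x\we d_h$, and the last term tends to zero as $h\to0$. Since $M\we\pa_xd_h=h^{-1}(M-M^h)\we\ga_x^h$ is bounded, the functions $M\we d_h$ are equi-Lipschitz in $x$. They converge to $L$, so $\ga_t\we d_h\to j_x$ in distributions.
\end{proof}

\begin{remark}
Definition~\ref{sol} includes every Lipschitz flow satisfying \eqref{flow} with bounded dissipation. In particular it includes classical solutions, and polygonal motions for as long as their field $N$ stays in $W$.

Indeed, let $\ga$ be Lipschitz in $(x,t)$, with $|\ga_x|\ge c>0$, $\mu\in L^\infty(0,T;H^1)$ and $\ga_t\we\ga_x=j_x$. Let $M(t)$ be the transversal field of least $L^2$ norm. By \eqref{M}, $\psi=\Lambda\vp\pm\rho$ and $Q=\Lambda N\pm M$ satisfy $\psi(y)\ge Q\we y$, with equality at $y=\ga_x$. Forward and backward difference quotients in time then give $\pa_t\psi(\ga_x)=(Q\we\ga_t)_x-Q_x\we\ga_t$. Subtracting the two identities,
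\begin{equation}\label{stretch}
\pa_t\rho(\ga_x)=(M\we\ga_t)_x+\lambda\mu j_x .
\end{equation}
So $\rho(\ga_x)$ has an $x$-primitive which is Lipschitz in $(x,t)$, and $\ga$ has a Lipschitz reparametrization with constant speed. For the latter, \eqref{stretch} shows that $a=M\we\ga_t$ is Lipschitz in $x$.
\end{remark}

\section{Short-time existence and uniqueness}\label{sec3}

\begin{theorem}\label{main}
Assume \eqref{H} and let $\ga_0$ be $R$-admissible. There is $T=T(\Lambda,R)>0$ such that the following hold.
\begin{itemize}
\item[(i)] There is a solution on $[0,T]$ with $\ga(0)=\ga_0$. Along it $A$ and $\omega$ are constant, $\D(\ga(t))\le2\D(\ga_0)$, and $P$ is Lipschitz with $\dot P=-D=-\D(\ga)$ a.e. For every smooth $Z:\R^2\to\R^2$,
\begin{equation}\label{weak}
\frac d{dt}\int Z(\ga)\we\ga_x=-\int j\,\pa_x\bigl[(\operatorname{div}Z)(\ga)\bigr].
\end{equation}
\item[(ii)] Two solutions with the same initial curve coincide on their common time interval, up to a time-dependent rotation of $\T$.
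\item[(iii)] Let smooth pairs converge to $(\vp,\rho)$, and let smooth curves, $2R$-admissible for these pairs, converge uniformly to $\ga_0$. Then the corresponding classical flows exist on $[0,T]$ and converge to $\ga$ in the Hausdorff distance, uniformly in time.
\end{itemize}
\end{theorem}

If $\ga_0$ is injective, so is $\ga(t)$ for small $t$. This follows from continuity and from the fact that $N(x_0)\we\ga_x(x)>0$ for $|x-x_0|\le c(\Lambda,R)$. In that case \eqref{weak} is the usual distributional form of \eqref{flow} for the enclosed sets.

The theorem is proved at the end of the section. We begin with the basic estimate.

\begin{lemma}\label{key}
Consider a classical solution of \eqref{flow} for a smooth pair, and set
\[
v=j_\si,\qquad G=\int g\,v_\si^2\,d\si,\qquad \kappa=\|\mu\|_\infty+D^{1/3},\qquad X=\|j\|_\infty^2+\|\mu v\|_\infty .
\]
Then $\dot P=-D$ and, with $C$ depending only on $\Lambda$,
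\begin{equation}\label{keyest}
\dot D+G\le C\kappa^4D,\qquad X\le C\bigl(\kappa^4+(\kappa G)^{1/2}\bigr),\qquad L^{-1}\le C\kappa .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Parametrize the flow so that $\ga_t=vM$. Since $(vM)_\si=v_\si M+\lambda\mu v\ga_\si$, we have $\pa_t(d\si)=\lambda\mu v\,d\si$ and $\pa_t\ga_\si=v_\si M$. Therefore
\[
\vartheta_t=-gv_\si,\qquad \mu_t=-(gv_\si)_\si-\lambda\mu^2v,\qquad \dot P=\int\mu v\,d\si=-D .
\]
As in \cite{FJM} we differentiate the dissipation:
\begin{equation}\label{ident}
\frac12\dot D=-\int\Bigl(v\mu_t+\frac12\lambda\mu vj^2\Bigr)d\si=-G+\int\lambda\mu v\,\Psi\,d\si,\qquad \Psi:=\mu v-\frac12j^2 .
\end{equation}

\textbf{Step 2.} From $P=\int(N-N(0))\we\ga_\si\,d\si\le C\kappa L^2$ we get $L\ge c/\kappa$. On an arc of $\si$-length $c/\kappa$ the integral of $|j|+\mu^2$ is at most $C\kappa$. So \eqref{weight}, with a cut-off function $f$, gives $\int_I\mu^2g^{-1}d\si\le C\kappa$ on every arc $I$ of length $c/(2\kappa)$. Since $\Psi_\si=\mu v_\si$, it follows that
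\[
\operatorname{osc}_I\Psi\le C(\kappa G)^{1/2}.
\]
Let $\zeta$ be supported in $I$, with $\int\zeta\,d\si=1$, $0\le\zeta\le C\kappa$ and $|\zeta_\si|\le C\kappa^2$. Then
\[
\Bigl|\int\Psi\zeta\,d\si\Bigr|=\Bigl|\int\Bigl(\mu j\zeta_\si+\frac32j^2\zeta\Bigr)d\si\Bigr|\le C\kappa^4 .
\]
Hence $\|\Psi\|_\infty\le C(\kappa^4+(\kappa G)^{1/2})$. At a maximum point of $j^2$ we have $v=0$, so $\|j\|_\infty^2\le2\|\Psi\|_\infty$. Thus $X\le4\|\Psi\|_\infty$, which proves the second inequality in \eqref{keyest}.

\textbf{Step 3.} Put $Q=\kappa^4D$ and $U=\int\mu^2v^2d\si+XD+Q$. As $D\le\kappa^3$, Step~2 gives $XD\le C(Q+(QG)^{1/2})$. By \eqref{weight} with $f=\mu^2j^2$,
\[
\int\frac{\mu^4j^2}g\,d\si\le C\int\bigl(\mu^2|j|^3+|\mu|^3|jv|+\mu^4j^2\bigr)d\si\le C(QU)^{1/2}.
\]
Consequently
\[
\int\mu^2v^2d\si=-\int\mu^2jv_\si\,d\si-2\int\mu vj^2d\si\le CG^{1/2}(QU)^{1/4}+2XD .
\]
Thus $U\le C\bigl(G^{1/2}(QU)^{1/4}+(QG)^{1/2}+Q\bigr)$, and Young's inequality yields $U\le\e G+C_\e Q$ for every $\e>0$. The last integral in \eqref{ident} is at most $\Lambda U$, and the lemma follows.
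\end{proof}

We say that a classical solution is \emph{normalized} if it has constant speed $L(t)$ and $\int a=0$, where $a=M\we\ga_t$. This can always be achieved by reparametrizing. Then \eqref{eq} holds, and \eqref{stretch} reads $\dot L=a_x+L\lambda\mu v$. Hence
\begin{equation}\label{abound}
|\dot L|+\|a\|_{W^{1,\infty}}\le CLX .
\end{equation}

\begin{lemma}\label{classical}
For a smooth pair, the classical solution starting from a smooth closed immersed curve exists as long as $\kappa$ stays bounded. If the initial curve is $R$-admissible, there are $T,R',C$ depending only on $\Lambda,R$ such that on $[0,T]$ the solution exists, is $R'$-admissible and satisfies $D(t)\le e^{Ct}D(0)\le2D(0)$.
\end{lemma}

\begin{proof}
For a normal graph over the initial curve, \eqref{flow} has the form $u_t=-F_1(x,u,u_x)u_{xxxx}+F_2(x,u,\dots,u_{xxx})$, with $F_1>0$ and $F_2$ smooth. Such an equation has a unique smooth solution for a short time \cite{MM}.

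Suppose that $\kappa$ is bounded on a bounded time interval. By Lemma~\ref{key}, $L$ and $1/L$ are bounded and $X\in L^2$. For the normalized solution,
\[
\vartheta_t=-gL^{-4}\vartheta_{xxxx}+a\mu,\qquad\vartheta_x=L\mu,\qquad a_x=\dot L-L^{-1}\lambda\mu\mu_{xx},
\]
where $g>0$ and $\lambda$ are smooth periodic functions of $\vartheta$. For $k\ge2$, apply $\pa_x^{k-2}$ to the first equation and multiply by $\pa_x^{k+2}\vartheta$. Since $\mu$ is bounded, Moser's product inequality bounds the $L^2$ norm of the lower order terms by $C(1+\|\mu\|_{H^k}+X\|\mu\|_{H^{k-2}})$, where $C$ may now depend on the pair. By interpolation, $y=1+\|\pa_x^k\vartheta\|_2^2$ satisfies $\dot y\le C(1+X^2)y$. So all derivatives remain bounded and the solution can be continued.

Finally, $|\omega|\le C(\Lambda,R)$. By \eqref{mean}, $\kappa\le C(\Lambda,R)$ as long as $D\le2D(0)+1$ and $P\ge P(0)/2$. The second assertion follows from $\dot P=-D$ and $\dot D\le C\kappa^4D$.
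\end{proof}

We next compare two $R$-admissible curves $\ga_1,\ga_2$ with fields $N_i,M_i$. In the next two lemmas constants depend only on $\Lambda$, $R$ and the parameters shown as subscripts. Set
\begin{gather*}
\xi=\ga_1-\ga_2,\qquad\bar\ga=\tfrac12(\ga_1+\ga_2),\qquad\eta_i=\xi\we\ga_{i,x},\qquad\beta_i=M_i\we\xi,\qquad q=\xi\we\xi_x,\\
b=(N_1-N_2)\we\xi_x,\qquad B=\int b,\qquad Y_0=\|\mu_1\eta_1\|_2+\|\mu_2\eta_2\|_2 .
\end{gather*}
The function $b$ is bounded, and it is the sum of the nonnegative terms $\vp(\ga_{2,x})-N_1\we\ga_{2,x}$ and $\vp(\ga_{1,x})-N_2\we\ga_{1,x}$. So $\|b\|_2\le CB^{1/2}$, and by \eqref{M}
\begin{equation}\label{beta}
M_i\we\xi_x=L_1-L_2+r_i,\qquad|r_i|\le\Lambda b,\qquad\beta_{i,x}=L_1-L_2+r_i-\lambda_i\mu_i\eta_i .
\end{equation}
Since $B=\int(\mu_1\eta_1-\mu_2\eta_2)$ and $\int\beta_{i,x}=0$, we obtain
\begin{equation}\label{crude}
B+|L_1-L_2|+\|\beta_{i,x}\|_1\le CY_0\le C\|\xi\|_\infty,\qquad\|\beta_{i,x}\|_2\le C(Y_0+B^{1/2}).
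\end{equation}
Let $w:\T\to\R$ satisfy $w_x=\xi\we\bar\ga_x$. Thus $w$ is the cumulated area between the curves. Then $\eta_1=w_x+q/2$, $\eta_2=w_x-q/2$, and
\begin{equation}\label{Bw}
B=-\int(\mu_1-\mu_2)_x\,w+\frac12\int(\mu_1+\mu_2)\,q .
\end{equation}

\begin{lemma}\label{static}
In this setting let $K=1+\|j_1\|_\infty+\|j_2\|_\infty<\infty$. Let $f:\T\to\R^2$ satisfy $\|f\|_{W^{1,\infty}}\le R$ and $\int f\we\bar\ga_x\ge1$, and put
\[
E=\|w\|_2^2+\Bigl(\int f\we\xi\Bigr)^2 .
\]
For every $\e>0$ there is $\delta=\delta(\e,\Lambda,R)>0$ such that, if $\|\xi\|_\infty\le\delta$, then for $i=1,2$
\[
(L_1-L_2)^2+\|\beta_i\|_\infty^2+\|q\|_2^2+\|\mu_iq\|_1+\Bigl|\int j_i(\beta_iw)_x\Bigr|\le\e B+C_\e K^2E .
\]
\end{lemma}

\begin{proof}
Let $\delta\le1$, $Y=Y_0+E^{1/2}$ and $S=Y+B^{1/2}$.

\textbf{Step 1.} By \eqref{frame},
\[
\beta_i\,f\we\bar\ga_x=(M_i\we\bar\ga_x)\,f\we\xi-w_x\,f\we M_i .
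\]
By \eqref{beta} and \eqref{crude}, $\|M_i\we\bar\ga_x-L_i\|_1\le CY$. Integrating the last term by parts, we find $|\int\beta_i\,f\we\bar\ga_x|\le CY$. Since $\operatorname{osc}\beta_i\le CY$, this gives $\|\beta_i\|_\infty\le CY$.

\textbf{Step 2.} We claim that $e_i=\xi_x\we N_{i,x}$ satisfies $\|e_i\|_1\le CB^{1/2}$. By symmetry take $i=1$, so that $e_1=N_{1,x}\we\ga_{2,x}$. As $N_1$ has values in $W$, for all $h>0$
\[
\bigl(N_1(x\pm h)-N_1(x)\bigr)\we\ga_{2,x}(x)\le b(x).
\]
By \eqref{BV}, $\|N_1(\cdot\pm h)-N_1\mp hN_{1,x}\|_1\le Ch^2$. Hence $h\|e_1\|_1\le B+Ch^2$ for all $h>0$, which proves the claim. Now let $u_i=\mu_i\eta_i=\xi\we N_{i,x}$. By \eqref{BV} again,
\begin{equation}\label{ux}
u_{i,x}=\mu_{i,x}\eta_i+\alpha_i,\qquad\alpha_i:=e_i+\beta_i\pi_i,\qquad|\alpha_i|(\T)\le CS .
\end{equation}

\textbf{Step 3.} By \eqref{frame} and \eqref{beta}, $L_iq=\eta_i(L_1-L_2+r_i)+\beta_i\,\ga_{i,x}\we\xi_x$. The previous steps then give
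\begin{equation}\label{q}
\|q\|_2\le C(Y+\delta B^{1/2}),\qquad\|\mu_iq\|_1\le CYS,\qquad\|\mu_iq\|_2\le CY .
\end{equation}
In particular $\|\mu_iw_x\|_2\le CY$, so that
\[
\|\mu_iw\|_\infty^2\le C\|\mu_iw\|_2\|\mu_iw\|_{H^1}\le CKE^{1/2}Y .
\]
Using $\eta_i=w_x\pm q/2$ and \eqref{ux}, we compute
\[
\|u_i\|_2^2=-\int w\,(\mu_iu_i)_x\pm\frac12\int u_i\mu_iq=-2\int w\mu_{i,x}u_i-\int\mu_iw\,d\alpha_i\pm\frac12\int u_i\mu_iq .
\]
Since $|u_i|\le C\delta$ and $Y\le S$, Young's inequality yields
\[
Y^2\le CKE^{1/2}Y+C(KE^{1/2}Y)^{1/2}S+C\delta S^2\le C\delta S^2+C_\delta K^2E .
\]
For small $\delta$ we conclude that
\begin{equation}\label{Y}
Y^2\le C\delta B+C_\delta K^2E .
\end{equation}

\textbf{Step 4.} By \eqref{ux},
\[
\int j_i(\beta_iw)_x=\int j_i\beta_{i,x}w-\frac1{L_i}\int\beta_{i,x}u_i-\frac1{L_i}\int\beta_i\,d\alpha_i\mp\frac12\int j_i\beta_iq .
\]
By \eqref{crude}, \eqref{q} and $\|j_i\|_2\le C$, the modulus of this expression is at most $C(KE^{1/2}+Y)S$. So the left-hand side in the statement is at most $C(KE^{1/2}+Y)S+C\delta^2B$. By \eqref{Y} this does not exceed $C\delta^{1/2}B+C_\delta K^2E$.
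\end{proof}

\begin{lemma}\label{dynamic}
Let $\ga_1$ be a solution. Let $\ga_2$ be either a solution, in which case we set $\chi=1$, or an admissible curve independent of time, in which case we set $\chi=0$ and $a_2=0$. Assume $\ga_1(t_0)=\ga_2(t_0)$ and define
\[
w(t)=\int_{t_0}^t\bigl(j_1-\chi j_2+\xi\we\bar\ga_t\bigr)\,dt' .
\]
Then $w_x=\xi\we\bar\ga_x$. As long as the assumptions of Lemma~\ref{static} hold with $\|\xi\|_\infty\le\delta(\Lambda,R)$,
\begin{equation}\label{gron}
\frac d{dt}\|w\|_2^2\le C\bigl(K^2+\|a_1\|_{W^{1,\infty}}^2+\|a_2\|_{W^{1,\infty}}^2\bigr)E+C(1-\chi)\|w\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $2\xi\we d\bar\ga=\ga_1\we d\ga_1-\ga_2\we d\ga_2+d(\ga_1\we\ga_2)$. So Lemma~\ref{area} gives $\pa_t(\xi\we\bar\ga_x)=\pa_x(j_1-\chi j_2+\xi\we\bar\ga_t)$, which is the first claim. In particular $w\in L^2(H^1)\cap H^1(H^{-1})$. If $\chi=1$, by \eqref{eq}
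\[
\frac12\frac d{dt}\|w\|_2^2=\int(j_1-j_2)w+\sum_{i=1}^2\frac1{2L_i}\int\bigl(j_i(\beta_iw)_x+a_i\eta_iw\bigr).
\]
Here $\int a_i\eta_iw=-\frac12\int a_{i,x}w^2\pm\frac12\int a_iqw$, and by \eqref{Bw}
\[
L_1\int(j_1-j_2)w=-B+\frac12\int(\mu_1+\mu_2)q-(L_1-L_2)\int j_2w .
\]
Apply Lemma~\ref{static} with $\e$ so small that all multiples of $\e B$ are absorbed by $-B/L_1$. This gives \eqref{gron}. If $\chi=0$, the term $i=2$ of the sum is replaced by $\int j_2w\le C\|w\|_2$.
\end{proof}

We have no uniform estimate on the time derivatives of $N$ and $M$. To pass to the limit in the product $j_xM$ we therefore prove that the fluxes converge strongly.

\begin{proposition}\label{compact}
Let smooth pairs $(\vp_n,\rho_n)$ converge to $(\vp,\rho)$. Let $\ga_n$ be corresponding normalized classical solutions on $[0,T]$, $R$-admissible at all times, with $\ga_n(0)$ equibounded. Then a subsequence converges uniformly to a solution $\ga$, and $j_n\to j$ in $L^2(\T\times(0,T))$.
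\end{proposition}

\begin{proof}
\textbf{Step 1.} By Lemma~\ref{key}, $X_n$ is bounded in $L^2(0,T)$. By \eqref{abound} and \eqref{eq}, so are $\dot L_n$, $\|a_n\|_{W^{1,\infty}}$ and $\|\ga_{n,t}\|_{H^{-1}}$. Along a subsequence the assumptions of Lemma~\ref{closure} hold, and $a_n,X_n,D_n$ converge weakly to $a,\bar X,\bar D$. The functions $j$ and $a$ have the integrability required in Definition~\ref{sol}. Lemma~\ref{closure}, applied at fixed times, shows that $P_n(t)\to P(t)$ for all $t$. Hence $\dot P=-\bar D$.

\textbf{Step 2.} We prove that $\bar D\le D$ a.e. Fix a Lebesgue point $t_0$ of $\bar D$, $\bar X$, $\|j\|_\infty$ and $t\mapsto j(t)\in L^2$, at which $N(t_0)$ is a Cahn--Hoffman field and $\liminf X_n(t_0)<\infty$. Almost every time has these properties. In this step we pass to a further subsequence with $X_n(t_0)$ bounded, and constants may depend on $t_0$.

Choose a smooth $f$ with $\int f\we\ga_x(t_0)=2$. For small $h$ and large $n$, Lemma~\ref{dynamic} with $\chi=0$ applies to $\ga_n(t)$ and $\ga_n(t_0)$ on $J=[t_0,t_0+h]$. There $|\int f\we\xi_n|\le C\int_J(1+X_n)\,dt$, and the limit of this bound is at most $Ch$. By \eqref{gron} and Gronwall's lemma, $\limsup_n\|w_n(t_0+h)\|_2\le Ch$.

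Let $w^h$ be a limit point of $w_n(t_0+h)$. Then $w^h_x=\xi\we\bar\ga_x$ for the curves $\ga_1=\ga(t_0+h)$ and $\ga_2=\ga(t_0)$, and $E\le Ch^2$. For smooth $\zeta$, \eqref{eq} and \eqref{crude} give
\[
\Bigl|\int\zeta\,\xi_n\we\ga_{n,t}\Bigr|=\frac1{L_n}\Bigl|\int j_n(\zeta\,M_n\we\xi_n)_x+\zeta a_n\,\xi_n\we\ga_{n,x}\Bigr|\le C_\zeta(1+X_n)\|\xi_n\|_\infty^{1/2}.
\]
Thus $\int\zeta w^h=h\int\zeta j(t_0)+o(h)$. Being bounded in $L^2$, $w^h/h$ converges weakly to $j(t_0)$.

Let $h\to0$ along a sequence with $\|j(t_0+h)\|_\infty$ bounded. By \eqref{Bw} and Lemma~\ref{static}, $B\le Ch$. The same lemma then gives $\|\mu_2q\|_1\le C\e h+C_\e h^2$, so $\|\mu_2q\|_1=o(h)$. As $N_2\in W$,
\[
P(t_0)-P(t_0+h)\le-\int N_2\we\xi_x=L_2\int j_2w^h+\frac12\int\mu_2q=hD(t_0)+o(h).
\]
Hence $\bar D(t_0)\le D(t_0)$.

\textbf{Step 3.} By Step~2, $\lim\iint L_nj_n^2\le\iint Lj^2$, so $j_n\to j$ strongly. The quantity $L_n\int\mu_n$ is the increment of $\vartheta_n$ over a period and does not depend on $t$. Therefore $\mu_n\to\mu$ strongly as well, and $M$ is transversal. We can now pass to the limit in \eqref{eq}, using $j_{n,x}M_n=(j_nM_n)_x-j_nM_{n,x}$ and \eqref{prod}.
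\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1.} (\emph{Uniqueness}) Let $\ga_1,\ga_2$ be solutions. The set of times at which they agree up to a rotation of $\T$ is closed. So it suffices to show that if $\ga_1(t_0)=\ga_2(t_0)$, then they agree in this sense for a short time after $t_0$.

Choose a smooth $f$ with $\int f\we\ga_{1,x}(t_0)=2$, and consider
\[
\Phi(r,t)=\int f(x)\we\bigl(\ga_1(x,t)-\ga_2(x+r,t)\bigr)\,dx .
\]
Near $(0,t_0)$ we have $\pa_r\Phi\le-1$, and $|\pa_t\Phi|$ is bounded by an $L^2$ function of $t$. Hence there is $r\in H^1$ with $r(t_0)=0$ and $\Phi(r(t),t)=0$. The map $\ga_2(x+r(t),t)$ is again a solution, with $a_2$ increased by $L_2\dot r$. We may thus assume $\int f\we\xi=0$, that is, $E=\|w\|_2^2$.

By \eqref{gron}, $w=0$ for a short time. Then \eqref{Bw} and Lemma~\ref{static} give $B=0$, and next $\beta_1=q=0$. So $\eta_1=0$, and $\xi=0$ by \eqref{frame}. The definition of $w$ shows also that $j_1=j_2$.

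\textbf{Step 2.} (\emph{Existence and convergence}) Take a field of $\ga_0$ with $D=\D(\ga_0)$. By \eqref{mean} it satisfies $\|\mu\|_{H^1}\le C(\Lambda,R)$. Approximate $\ga_0$ by Lemma~\ref{approx}. Lemma~\ref{classical} and Proposition~\ref{compact} provide a solution on $[0,T]$.

The identities $\dot P=-D$ and \eqref{weak} hold for the classical flows and pass to the limit, because $j_n\to j$ strongly. The choice $Z(z)=z$ shows that $A$ is constant. Lemma~\ref{closure} gives the constancy of $\omega$ and the bound on $\D(\ga(t))$.

Moreover $D(t)\le e^{Ct}\D(\ga_0)$ for a.e.\ $t$. By Step~1 we may restart the construction at any Lebesgue point $t_0$ of $D$, and this gives $D(t_0)=\D(\ga(t_0))$. Finally, (iii) follows from Lemma~\ref{classical}, Proposition~\ref{compact} and Step~1.
\end{proof}

\section{Asymptotic stability}\label{sec4}

By Theorem~\ref{main}, each admissible curve generates a unique maximal solution, along which $\dot P=-\D$ and \eqref{weak} hold. We now consider curves whose field winds once around $\pa W$. The smallness assumption below is invariant under dilations.

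\begin{theorem}\label{stab}
Assume \eqref{H} and let $\ga_0$ be admissible with $\omega=1$ and $A>0$.
\begin{itemize}
\item[(i)] There is $\delta_0=\delta_0(\Lambda)>0$ such that the solution is global if $P(\ga_0)^3\D(\ga_0)\le\delta_0$.
\item[(ii)] Whenever the solution is global, $\D(\ga(t))$ decays exponentially, and $\ga(t)$ converges exponentially fast in the Hausdorff distance to a translate of $r\,\pa W$, where $r^2|W|=A$. For large $t$ the curve is convex. If $W$ is a polygon, it is then a polygon with the same normals as $W$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Step 1.} Let $\mathcal E=P-2(|W|A)^{1/2}$. The Wulff inequality \cite{T} states that a set $F$ has energy at least $2(|W||F|)^{1/2}$. Applied to the superlevel sets of the winding number, it gives $\mathcal E\ge0$.

Take a field with $D=\D$, and put $\bar\mu=2|W|/P$ and $z=N-\bar\mu\ga$. Then
\[
\int z\we z_x=2|W|-2\bar\mu P+2\bar\mu^2A=-2|W|\Bigl(1-\frac{4|W|A}{P^2}\Bigr).
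\]
On the other hand $z_x=(\mu-\bar\mu)\ga_x$, so $|\int z\we z_x|\le\|z_x\|_1^2\le CL^3\D$ by \eqref{mean}. Therefore
\begin{equation}\label{loj}
\mathcal E\le C(\Lambda)P^4\D .
\end{equation}
Inequalities of this kind are used for area preserving curvature flows in \cite{JMPS,Kim}.

\textbf{Step 2.} By scaling assume $P(\ga_0)=1$, so that $2(|W|A)^{1/2}\le P\le1$. By \eqref{mean} and Theorem~\ref{main} there is $T_0>0$, depending only on $\Lambda$ and on a lower bound for $A$, with the following property. If $\D(t_0)\le1$, the solution exists on $[t_0,t_0+2T_0]$ and $\D\le2\D(t_0)$ there.

Since $\dot{\mathcal E}=-\D$, some $t_1\in[t_0+T_0,t_0+2T_0]$ satisfies $\D(t_1)\le\mathcal E(t_0)/T_0$. If $\mathcal E(t_0)\le T_0$, we can iterate. In that case the solution is global, and $\D(t)\le2\mathcal E(t-4T_0)/T_0$ for large $t$.

Under the assumption of (i), \eqref{loj} gives $\mathcal E(0)\le C\delta_0$, and hence also a lower bound for $A$. So we may take $t_0=0$ if $\delta_0$ is small. For any global solution, \eqref{loj} gives $\dot{\mathcal E}\le-c\mathcal E$, and $\D$ is integrable. So a suitable $t_0$ exists, and $\mathcal E+\D\le Ce^{-ct}$.

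\textbf{Step 3.} By \eqref{mean}, for the minimizing field $\mu=1/r+O(e^{-ct})$, with a smaller $c$. Thus $\ga(t)=p(t)+rN+O(e^{-ct})$ in $W^{1,\infty}$, for some $p(t)\in\R^2$. The first moment of the enclosed area is then
\[
\frac13\int\ga\,(\ga\we\ga_x)=A\,p(t)+\int_{rW}y\,dy+O(e^{-ct}).
\]
By \eqref{weak} its time derivative is bounded by $C\D^{1/2}$. Hence $p(t)$ converges exponentially fast. Once $\mu>0$, the field $N$ runs monotonically once through $\pa W$ and $\ga_x=N_x/\mu$. This gives the last two assertions.
\end{proof}

\section{Smooth initial curves}\label{sec5}

If $W$ has a facet, a circle is not admissible and facets must form instantly. The scale invariant form of Lemma~\ref{key} allows us to start the flow from such curves.

\begin{theorem}\label{smoothdata}
Assume \eqref{H}, and let $\ga_0$ parametrize a smooth Jordan curve with $\rho(\ga_{0,x})$ constant. There are $T,C>0$, depending only on $\Lambda$ and on the curve, and a continuous map $\ga$ on $\T\times[0,T]$ with $\ga(0)=\ga_0$, which is a solution on $[t_0,T]$ for every $t_0\in(0,T)$. Moreover
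\[
\D(\ga(t))\le Ct^{-2/3},\qquad 0\le P(\ga_0)-P(\ga(t))\le Ct^{1/3}.
\]
\end{theorem}

\begin{proof}
In Steps 1--3 we consider a smooth pair and the normalized classical flow of the given curve, at small times $t$ within its interval of existence. Constants depend only on $\Lambda$ and on the curve.

\textbf{Step 1.} Let $0<r\le1$. Mollify the initial field $N_0$ in arclength at scale $r$, with an even nonnegative kernel. Extend the result constantly along the normals and multiply by a fixed cut-off function. This produces a smooth $Z:\R^2\to W$ with $|\nabla^kZ|\le Cr^{-k}$ for $k\le2$. The function
\[
F=\int\bigl(\vp(\ga_x)-Z(\ga)\we\ga_x\bigr)
\]
has a nonnegative integrand. Moving the mollifier onto the initial tangent, we get $F(0)\le Cr^2$. By \eqref{weak},
\[
\dot F\le-D+Cr^{-2}D^{1/2}\le-\tfrac12D+Cr^{-4}.
\]
For a given $t$ we choose $r=t^{1/6}$ and obtain
\begin{equation}\label{drop}
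F(t)+\int_0^tD\,dt'\le C_1t^{1/3}.
\end{equation}
In particular $L\ge c$.

\textbf{Step 2.} Let $k=\|\mu(t)\|_\infty$. We have $|\mu|\ge k/2$ on an arc $I$ of $\si$-length $\ell=\min\{L,k^2/(4D)\}$. There $\ga_\si=N_\si/\mu$ and $\int_I|j|\,d\si\le k/2$. An integration by parts gives
\[
\Lambda^{-2}\ell\le F(t)+\int_I\mu^{-1}Z(\ga)\we N_\si\,d\si\le Ct^{1/3}+\frac Ck\Bigl(1+\frac\ell r\Bigr).
\]
If $kr$ exceeds a large constant, it follows that $\ell\le C(t^{1/3}+1/k)<L$, and so $k^2\le CD(t^{1/3}+1/k)$. In all cases
\begin{equation}\label{kap}
\kappa\le C\bigl(t^{-1/6}+t^{1/6}D^{1/2}+D^{1/3}\bigr).
\end{equation}

\textbf{Step 3.} By \eqref{drop} there is $t'\in[t/2,t]$ with $D(t')\le2C_1t^{-2/3}$. After $t'$, as long as $D\le4C_1t^{-2/3}$, \eqref{kap} gives $\kappa\le Ct^{-2/9}$. So $\dot D\le Ct^{-8/9}D$ by Lemma~\ref{key}. On $[t',t]$ the dissipation thus grows at most by the factor $\exp(Ct^{1/9})$, which is less than $2$ for $t\le T$. By Lemma~\ref{classical} the flow exists on $[0,T]$, and
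\[
D\le Ct^{-2/3},\qquad\kappa\le Ct^{-2/9}.
\]
Now \eqref{keyest} gives $\int_{t/2}^tG\le Ct^{-2/3}$, and then $\int_{t/2}^tX\le Ct^{1/18}$. By \eqref{eq} and \eqref{abound}, $\|\ga_t\|_{H^{-1}}\le C(\kappa D^{1/2}+X)$. Summing over dyadic intervals,
\begin{equation}\label{init}
\int_0^t\|\ga_t\|_{H^{-1}}\,dt'\le Ct^{1/18}.
\end{equation}

\textbf{Step 4.} Let smooth pairs converge to $(\vp,\rho)$. By Proposition~\ref{compact}, a diagonal subsequence of the flows converges to a solution on every $[t_0,T]$. The curves are equi-Lipschitz, so \eqref{init} gives uniform equicontinuity at $t=0$. Hence the limit attains $\ga_0$. The two estimates pass to the limit by Lemma~\ref{closure}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{approx}]
Let $\mathbf N:\R\to\pa W$ be a counterclockwise parametrization with $\rho(\mathbf N')=1$, and let $\ell$ be its period. Let $\mathbf T:\R\to\{\rho=1\}$ satisfy $\mathbf T\we\mathbf T'=1$. The Gauss map of $W$, that is, the relation $\mathbf N(\vartheta)\we\mathbf T(p)=\vp(\mathbf T(p))$, lifts to a maximal monotone graph $p\in H(\vartheta)$. It is multivalued only at the countably many corners, and $\mathbf N'=\mathbf T\circ H$ elsewhere. On the cone of directions belonging to a corner $\vp$ is linear, hence so is $\rho$ by \eqref{H}. Therefore $\mathbf T$ is affine on each interval $H(\vartheta)$.

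Define $\mathbf N_n,\mathbf T_n,H_n,\ell_n$ in the same way. With suitable origins, $\ell_n\to\ell$, the parametrizations converge locally uniformly, and the smooth increasing functions $H_n$ converge to $H$ away from the corners.

Write $N=\mathbf N(\vartheta)$ and $\ga_x=L\mathbf T(p)$, with $\vartheta$ Lipschitz and $p\in H(\vartheta)$. Then $\vartheta(x+1)=\vartheta(x)+\omega\ell$. Moreover $\vartheta_x=L\mu$, since both sides vanish a.e.\ where $N$ is a corner. Minimizing a convex coercive functional, we find $u_n\in H^2(\T)$ such that
\[
\int_0^1\bigl(u_n''\zeta''+u_n\zeta\bigr)=\int_0^1(p-p_n)\zeta\quad\text{for all }\zeta\in H^2(\T),\qquad p_n=H_n(\vartheta_n),\quad\vartheta_n=\frac{\ell_n}\ell\vartheta+u_n .
\]
Fix $\delta>0$. For large $n$, monotonicity gives $p_n\ge p-\delta$ where $u_n\ge\delta$, and $p_n\le p+\delta$ where $u_n\le-\delta$. So $(p-p_n)u_n\le\delta|u_n|+C\delta$ everywhere. Taking $\zeta=u_n$ shows that $u_n\to0$ in $H^2$.

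It follows that $p_n$ is bounded, $p_n\rightharpoonup p$, and $\operatorname{dist}(p_n,H(\vartheta))\to0$ pointwise. Since $\mathbf T$ is affine on each of the countably many nontrivial intervals $H(\vartheta)$, we get
\[
\mathbf N_n'(\vartheta_n)=\mathbf T_n(p_n)\rightharpoonup\ga_x/L .
\]
After a slight mollification we may assume that $\vartheta_n$ is smooth.

It remains to close the curves. The values of $\ga_x$ span $\R^2$. Otherwise $\ga_x$ would be parallel to a fixed vector, and the continuity of $N$ would prevent it from changing sign. So there is a smooth $f:\T\to\R^2$ with $\int\ga_x\otimes f$ invertible. Hence there are vectors $c_n\to0$ such that
\[
\ga_{n,x}:=L(1+c_n\cdot f)\,\mathbf N_n'(\vartheta_n)
\]
has zero mean. The closed curve with this derivative and $\ga_n(0)=\ga(0)$ has Cahn--Hoffman field $\mathbf N_n(\vartheta_n)$, and $\mu_n=\vartheta_{n,x}/(L(1+c_n\cdot f))\to\mu$ in $H^1$. The changes of variable that make its speed constant converge smoothly to the identity, and the lemma follows.
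\end{proof}

\begin{thebibliography}{99}

\bibitem{AFJM} E.~Acerbi, N.~Fusco, V.~Julin, M.~Morini, \emph{Nonlinear stability results for the modified Mullins--Sekerka and the surface diffusion flow}, J. Differential Geom. 113 (2019).

\bibitem{BNP} G.~Bellettini, M.~Novaga, M.~Paolini, \emph{Facet-breaking for three-dimensional crystals evolving by mean curvature}, Interfaces Free Bound. 1 (1999).

\bibitem{B} F.~Bernis, \emph{Integral inequalities with applications to nonlinear degenerate parabolic equations}, in Nonlinear Problems in Applied Mathematics, SIAM, 1996.

\bibitem{CT} J.~W.~Cahn, J.~E.~Taylor, \emph{Surface motion by surface diffusion}, Acta Metall. Mater. 42 (1994).

\bibitem{CRCT} W.~C.~Carter, A.~R.~Roosen, J.~W.~Cahn, J.~E.~Taylor, \emph{Shape evolution by surface diffusion and surface attachment limited kinetics on completely faceted surfaces}, Acta Metall. Mater. 43 (1995).

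\bibitem{CMNP} A.~Chambolle, M.~Morini, M.~Novaga, M.~Ponsiglione, \emph{Existence and uniqueness for anisotropic and crystalline mean curvature flows}, J. Amer. Math. Soc. 32 (2019).

\bibitem{CN} A.~Chambolle, M.~Novaga, \emph{Existence and uniqueness for planar anisotropic and crystalline curvature flow}, arXiv:1302.2216.

\bibitem{EG} C.~M.~Elliott, H.~Garcke, \emph{Existence results for diffusive surface motion laws}, Adv. Math. Sci. Appl. 7 (1997).

\bibitem{EMS} J.~Escher, U.~F.~Mayer, G.~Simonett, \emph{The surface diffusion flow for immersed hypersurfaces}, SIAM J. Math. Anal. 29 (1998).

\bibitem{FJM} N.~Fusco, V.~Julin, M.~Morini, \emph{The surface diffusion flow with elasticity in the plane}, Comm. Math. Phys. 362 (2018).

\bibitem{GG} M.-H.~Giga, Y.~Giga, \emph{Crystalline surface diffusion flow for graph-like curves}, Discrete Contin. Dyn. Syst. 43 (2023).

\bibitem{GKL} Y.~Giga, H.~Kuroda, M.~{\L}asica, \emph{A few topics on total variation flows}, arXiv:2401.17179.

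\bibitem{GP} Y.~Giga, N.~Po\v z\'ar, \emph{Motion by crystalline-like mean curvature: a survey}, arXiv:2112.05294.

\bibitem{JMPS} V.~Julin, M.~Morini, M.~Ponsiglione, E.~Spadaro, \emph{The asymptotics of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions}, Math. Ann. 387 (2023).

\bibitem{Ka} Y.~Kashima, \emph{A subdifferential formulation of fourth order singular diffusion equations}, Adv. Math. Sci. Appl. 14 (2004).

\bibitem{Kim} E.~Kim, \emph{Area-preserving crystalline curvature flow in two dimensions}, arXiv:2606.06911.

\bibitem{Ku} A.~Kubin, \emph{On variational scheme modeling the anisotropic surface diffusion with elasticity in the plane}, arXiv:2506.14423.

\bibitem{MM} C.~Mantegazza, L.~Martinazzi, \emph{A note on quasilinear parabolic equations on manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012).

\bibitem{MNP} G.~Mercier, M.~Novaga, P.~Pozzi, \emph{Anisotropic curvature flow of immersed curves}, arXiv:1605.07860.

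\bibitem{Mu} W.~W.~Mullins, \emph{Theory of thermal grooving}, J. Appl. Phys. 28 (1957).

\bibitem{T} J.~E.~Taylor, \emph{Crystalline variational problems}, Bull. Amer. Math. Soc. 84 (1978).

\end{thebibliography}

\end{document}
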